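# Data sparse exact sampling of the critical Ising model in optimal complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm which draws an exact sample of the Ising model on a square with $N$ sites in expected time $\mathcal O(N)$. For free and constant boundary conditions the bound holds at every temperature and is uniform across the critical point. At and above the critical temperature it holds for all boundary conditions. It includes all precomputation and the cost of finite precision arithmetic. The best earlier bound at criticality that we know of is $N^{\omega/2+o(1)}$ arithmetic operations, where $\omega$ is the matrix multiplication exponent. Our algorithm samples the domain walls by nested dissection. The conditional probabilities on a separator are Schur complements of the fermionic covariance kernel, which is asymptotically smooth. We compress this kernel by interpolation, with an order that grows from the leaves to the root. A correlation inequality shows that the arising random matrices are well conditioned on average, so that low orders usually suffice. Certified enclosures and a multilevel hierarchy of orders make the output exact.

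**Keywords:** Ising model, perfect sampling, critical slowing down, hierarchical matrices, variable-order approximation

**MSC Classification:** 65C05, 65F55, 68W20, 82B20

## 1 Introduction

Section 1.1 describes the sampling problem, Section 1.2 reviews earlier work, and Section 1.3 explains the structure of the article.

### 1.1 Motivation

The Ising model on a grid of $N=n^2$ sites at inverse temperature $\beta>0$ is the probability measure

$$
\mu(\sigma)\propto\exp\Big(\beta\sum_{f\sim f'}\sigma_f\sigma_{f'}\Big),\qquad \sigma\in\{-1,1\}^N, \tag{1.1}
$$

where the sum runs over pairs of nearest neighbours. It is the standard test problem for Monte Carlo methods in statistical physics. At high temperature, distant spins are almost independent and local algorithms produce a sample in time proportional to $N$. At the critical point $\beta_c=\frac12\log(1+\sqrt2)$, correlations are present on all length scales and the cost per site of the known samplers diverges. This is called *critical slowing down*. Since the invention of cluster algorithms, much work has gone into reducing it, and the basic question is whether it can be removed altogether.

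We show that it can. The critical measure can be sampled exactly in optimal complexity, by which we mean that the expected cost is within a constant factor of the cost of drawing $N$ independent spins.

### 1.2 Related work

Most samplers are Markov chains. At $\beta_c$, Glauber dynamics mixes in polynomial time, but needs at least of order $N^{15/8}$ updates [18]. The Swendsen–Wang dynamics [24] is much faster in practice and also mixes in polynomial time [14]. Its autocorrelation time, counted in sweeps, is nevertheless bounded from below in terms of the specific heat [17], which diverges at $\beta_c$. Coupling from the past [22] makes monotone chains exact, but does not beat their mixing time. Exact samplers of linear cost are known under strong spatial mixing [1, 11], which fails at $\beta_c$. Indeed, every translation equivariant finitary coding of the critical model has infinite expected coding volume [2]. Samplers based on renormalization [4] or tensor networks [12] perform well in experiments, but have no proven complexity bound.

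A second class of methods uses the Pfaffian solution of the planar model [6, 15, 19]. Wilson [26] combined determinantal formulas with nested dissection and sampled planar structures in $\mathcal O(N^{3/2})$ arithmetic operations. Thomas and Middleton [25] did so for Ising models with general couplings. Fast matrix multiplication improves the count to $N^{\omega/2+o(1)}$ [20], which is $N^{9/8+o(1)}$ with the recently announced bound $\omega\le 9/4$ [21]. To the best of our knowledge, no bound $N^{1+o(1)}$ was known at criticality, even for approximate sampling. We take the order of sampling, one separator after the other, from these works.

The idea which gives linear cost comes from Dölz's multilevel covariance estimator [8]. There, an asymptotically smooth covariance kernel is interpolated on admissible blocks with an order that increases towards the root of a cluster tree. A hierarchy of such approximations is then used in such a way that the expensive ones are needed rarely. Variable orders go back to Sauter [23] and to Börm, Löhndorf, and Melenk [3]. We apply this idea to the covariance kernel of the Ising fermion.

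Several further tools are known. These are the compression of separator matrices in direct solvers [27], capacitance matrices [5], elimination for quasiseparable matrices [10], and raising the precision of a random decision only when it is in doubt [7]. What they do not provide is stability. A sampler conditions on events of exponentially small probability, and this could amplify the compression error exponentially. Our main new ingredients are a proof that this is unlikely and a cheap test which detects when it happens.

### 1.3 Outline

Section 2 introduces the notation, the algorithm, and all main statements. The proofs follow in Sections 3 to 5, and Section 6 discusses the scope of the result. Appendix A treats the evaluation of the kernel.

## 2 Statement of results

Section 2.1 contains the main theorem. Section 2.2 reduces it to computing conditional probabilities on separators, and Section 2.3 expresses these through a covariance kernel. The kernel is compressed in Section 2.4, and the sampler is assembled in Section 2.5.

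### 2.1 Measures considered for sampling

Let $n\ge2$. We place the spins on the $N=n^2$ unit squares of $[0,n]^2$. The measure (1.1) itself is said to have *free* boundary condition. A *fixed* boundary condition prescribes the spins of all squares touching the boundary, and it is *constant* if these spins are equal. We write

$$
z=e^{-2\beta},\qquad z_c=e^{-2\beta_c}=\sqrt2-1 .
$$

Time is measured on a random access machine with words of $\mathcal O(\log N)$ bits which can draw one fair random bit per step. We assume that $z$ can be computed to accuracy $2^{-k}$ in time $k^{\mathcal O(1)}$, as is the case for $z_c$ and for any fixed rational number.

**Theorem 2.1.** *Let $\beta$ belong to a compact subset of $(0,\infty)$, and assume that*

*(a) the boundary condition is free or constant, or*

*(b) $\beta\le\beta_c$ and the boundary condition is fixed, but otherwise arbitrary.*

*Then Algorithm 1 below terminates almost surely, its output has exactly the Ising distribution, and its expected running time is $\mathcal O(N)$.*

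Here and below, the constants in $\mathcal O(\cdot)$ and $\lesssim$ depend only on the compact set and on the time bound for computing $z$. In particular, they do not deteriorate as $\beta\to\beta_c$. All values of $z$ that we use lie in a fixed compact subinterval of $(0,1)$.

### 2.2 Considered dissection scheme

#### 2.2.1 Domain walls

For a rectangle $B\subset\mathbb Z^2$, let $E(B)$ be the set of lattice edges with at least one endpoint in $B$, and let $\delta B$ be the set of those with exactly one. For $P\subset E(B)$, let $\partial_BP$ be the set of vertices of $B$ which have odd degree in $P$. Given $\eta\subset S\subset E(B)$ and $X\subset B$, we set

$$
Z_B(S,\eta;X)=\sum_{\substack{P\subset E(B)\\ P\cap S=\eta,\ \partial_BP=X}}z^{|P\setminus S|}. \tag{2.1}
$$

We call $\eta$ *feasible* if $Z_B(S,\eta;\emptyset)>0$. The terms of this sum then define a probability measure $\nu_{B,S,\eta}$.

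Let $\Lambda=\{1,\dots,n-1\}^2$. The edges in $E(\Lambda)$ are exactly those which separate two spins. Such an edge is a *wall* if the two spins differ. The set of walls has distribution $\nu_{\Lambda,S_0,\eta_0}$. Here $S_0=\eta_0=\emptyset$ in the free case. In the fixed case $S_0=\delta\Lambda$, and $\eta_0$ is the set of walls of the boundary condition. The walls and a single spin determine all spins in time $\mathcal O(N)$. In the free case this spin is a fair bit.

#### 2.2.2 Cluster tree

The cluster tree has root $\Lambda$. A rectangle $B$ with more than one vertex is cut across its longer side into two children whose lengths differ by at most one. All clusters have aspect ratio at most three. We write $\ell=\ell_B$ for the number of vertices along the longer side. The *separator* of $B$ is the set of edges joining its two children.

We visit the clusters from the root to the leaves and sample the separator of each. When $B$ is reached, the edges of $E(B)$ whose states are known form the set $S_B=\delta B\setminus\delta\Lambda$ in the free case, and $S_B=\delta B$ in the fixed case. Once the separator is known too, the sum (2.1) factorizes over the children. By induction, the conditional distribution on $E(B)$ is $\nu_{B,S_B,\eta}$, where $\eta$ is the set of walls in $S_B$.

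#### 2.2.3 The ideal sampler

Fix a non-leaf cluster $B$. Its *ring* is the lattice cycle through the vertices at maximum-norm distance one from $B$. We list edges $e_1,\dots,e_s$ in five groups. Each of the first four groups consists of the edges of one side of the ring and the edges of $S_B$ ending on that side. Together they form $e_1,\dots,e_b$. The fifth group $e_{b+1},\dots,e_s$ is the separator. Each group lies within distance one of an axis-parallel line, and we sort it by the position of the midpoints along that line. Note that $s\lesssim\ell$.

For $j>b$, let $p_j$ be the conditional probability that $e_j$ is a wall, given the states on $S_B\cup\{e_{b+1},\dots,e_{j-1}\}$. With independent uniform random variables $U_j\in[0,1]$, the *ideal sampler* uses the rule

$$
e_j\text{ is a wall}\iff U_j<p_j. \tag{2.2}
$$

Our algorithm makes exactly these decisions, without computing the $p_j$ exactly.

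### 2.3 Conditional probabilities and the covariance kernel

Every vertex carries four *terminals* $\mathsf R,\mathsf L,\mathsf U,\mathsf D$. A horizontal edge owns the terminal $\mathsf R$ of its left endpoint and the terminal $\mathsf L$ of its right endpoint, in this order. A vertical edge owns $\mathsf U$ of its lower endpoint and $\mathsf D$ of its upper endpoint. Set

$$
A_0=\begin{pmatrix}0&1&-1&-1\\-1&0&1&-1\\1&-1&0&1\\1&1&-1&0\end{pmatrix},
\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$

Let $A$ be the antisymmetric operator on the terminals of $\mathbb Z^2$ which is the sum of a block $A_0$ for every vertex and a block $zJ$ for every edge. For $z\ne z_c$ it has an inverse $K$ with exponentially decaying entries, see Section 3.1. This is the covariance kernel of the Ising fermion.

We denote by $K_{jl}$ the $2\times2$ block of $K$ belonging to $e_j$ and $e_l$, and abbreviate $[j]=\{1,\dots,j\}$. The states of the edges enter through the matrices

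$$
M_j=K_{[j],[j]}+\operatorname{diag}(d_1J,\dots,d_jJ),\qquad
d_l=\begin{cases}-1/(1-z),&e_l\text{ is a ring edge},\\ 0,&e_l\in E(B)\text{ is a wall},\\ 1/z,&e_l\in E(B)\text{ is not a wall}.\end{cases} \tag{2.3}
$$

**Theorem 2.2.** *Let $z\neq z_c$, $b\le j\le s$, and $S=S_B\cup\{e_{b+1},\dots,e_j\}$. Let the set $\eta\subset S$ of walls be feasible. Then $M_j$ is invertible, and for $j<s$ it holds that*

$$
K_{j+1,j+1}-K_{j+1,[j]}M_j^{-1}K_{[j],j+1}=-\frac{p_{j+1}}{z}J. \tag{2.4}
$$

*If $a$ and $a'$ are terminals of edges $e,e'\in\{e_1,\dots,e_j\}$, then*

$$
\big|(M_j^{-1})_{aa'}\big|\le\sum_{X\subset(e\cup e')\cap B}\frac{Z_B(S,\eta;X)}{Z_B(S,\eta;\emptyset)}, \tag{2.5}
$$

*where edges are identified with their sets of endpoints.*

The ring makes the right-hand side of (2.5) independent of everything outside $B$. This is what allows us to average it over the states produced by the sampler. We write $M_j(z')$ for the matrix (2.3) formed with a parameter $z'$ in place of $z$.

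**Theorem 2.3.** *Under the assumptions of Theorem 2.1, let the states be generated by the ideal sampler with parameter $z$, which may equal $z_c$. There is a constant $c_0$ such that*

$$
\mathbb E\,\|M_j(z')^{-1}\|\lesssim\ell^{c_0}
$$

*for all $b\le j\le s$ and all $z'\ne z_c$ with $|z'-z|\le\ell^{-2}$.*

Throughout, $\|\cdot\|$ is the spectral norm.

### 2.4 Variable-order compression

We assign to the cluster $B$ the initial order

$$
k_B=\lceil\alpha(1+\log_2\ell_B)\rceil, \tag{2.6}
$$

which is bounded near the leaves and grows linearly with the height in the tree. We consider orders $k\ge k_B$ and write $\varepsilon=2^{-k}$. The proofs contain finitely many factors of the form $C\ell^ck^{c}$. We fix the constant $\alpha$ so large that each of them is at most $\varepsilon^{-1/2}$.

To stay away from the critical point, we choose a multiple $z_k$ of $\varepsilon^2$ with

$$
|z_k-z|\le4\varepsilon^2,\qquad |z_k-z_c|\ge\varepsilon^2. \tag{2.7}
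$$

If $z'$ is a multiple of $\varepsilon^2$ within $\varepsilon^2$ of $z$, then $z'$ or $z'+3\varepsilon^2$ will do. The derivative of $p_j$ with respect to $\log z$ is the conditional covariance of $\mathbf 1_{e_j\in P}$ and $|P|$, and hence is $\mathcal O(\ell^2)$. Thus

$$
|p_j(z_k)-p_j(z)|\le\varepsilon. \tag{2.8}
$$

Since $K$ is real and antisymmetric, $\mathrm iK$ is Hermitian. We compress it as follows.

**Theorem 2.4.** *Let $K$ be the kernel for the parameter $z_k$. In time $\ell k^{\mathcal O(1)}$ one can compute*

1. *index sets $\mathcal A_0,\dots,\mathcal A_s$ of size $\mathcal O(k^3)$, with $\mathcal A_0=\mathcal A_s=\emptyset$, such that the sets containing any given index are consecutive,*
2. *matrices $F_j$ and $G_j$ with two rows and norm at most $\varepsilon^{-3}$, whose nonzero columns lie in $\mathcal A_{j-1}$ and $\mathcal A_j$, respectively,*
3. *Hermitian $2\times2$ matrices $D_j$,*

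*all with entries in $\varepsilon^{20}(\mathbb Z+\mathrm i\mathbb Z)$, such that the Hermitian matrix $\widetilde H$ with blocks $\widetilde H_{jj}=D_j$ and $\widetilde H_{jl}=F_jG_l^*$ for $l<j$ satisfies*

$$
\|\widetilde H-\mathrm iK_{[s],[s]}\|\le\varepsilon^7 .
$$

### 2.5 The multilevel sampler

#### 2.5.1 Algorithmic realization

By (2.4), the probabilities $p_j$ appear in the pivots of block Gaussian elimination. We run this elimination twice on the compressed matrix, once with a small positive and once with a small negative diagonal shift. If the two runs have the same inertia, their pivots enclose the true one. If the enclosure does not decide (2.2), we increase the order.

**Algorithm 1** (exact sampler).

1. Visit the clusters $B$ from the root to the leaves.
2. If $B$ is not a leaf, call Algorithm 2 with $k=k_B,k_B+1,\dots$ until it succeeds. All calls use the same variables $U_j$, whose binary digits are drawn when first needed.
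3. If $B$ is a leaf, sample its at most four undetermined edges directly.
4. Convert the walls into spins.

**Algorithm 2** (one separator at order $k$). Let $u=(1,\mathrm i)^\intercal/\sqrt2$. Statements containing $\pm$ are executed for both signs.

1. Compute $z_k$ and the data of Theorem 2.4. Draw $t$ uniformly from $\{\varepsilon^4+r\varepsilon^5:r=0,\dots,2^k-1\}$. Set $Y_0^\pm=0$.
2. For $j=1,\dots,s$:
   - (a) Set $\Pi_j^\pm=D_j\pm tI-F_jY_{j-1}^\pm F_j^*$.
   - (b) If $j>b$, decide the state of $e_j$ as follows. *Fail* if the total number of negative eigenvalues of $\Theta_1^+,\dots,\Theta_{j-1}^+$ differs from that of $\Theta_1^-,\dots,\Theta_{j-1}^-$. Otherwise form
   $$I_j=\big[z_k\,u^*\Pi_j^-u-\varepsilon,\ z_k\,u^*\Pi_j^+u+\varepsilon\big].$$
   The first $k$ digits of $U_j$ confine $U_j$ to an interval of length $\varepsilon$. *Fail* if this interval meets $I_j$. Otherwise declare $e_j$ a wall if and only if it lies to the left of $I_j$.
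   - (c) Set $\Theta_j^\pm=\Pi_j^\pm+\mathrm i\,d_jJ$, with $d_j$ from (2.3) for the parameter $z_k$. *Fail* if $\Theta_j^\pm$ is singular.
   - (d) Set $V_j^\pm=G_j^*-Y_{j-1}^\pm F_j^*$ and
   $$Y_j^\pm=Y_{j-1}^\pm+V_j^\pm(\Theta_j^\pm)^{-1}(V_j^\pm)^*.$$
   Keep only the rows and columns in $\mathcal A_j$, and round to a Hermitian matrix with entries in $\varepsilon^{20}(\mathbb Z+\mathrm i\mathbb Z)$. *Fail* if an entry exceeds $\varepsilon^{-12}$ in modulus.
3. Return the states of $e_{b+1},\dots,e_s$.

Apart from the rounding in (d), step 2 is carried out in exact rational arithmetic.

#### 2.5.2 Correctness and cost

**Theorem 2.5.** *Let the assumptions of Theorem 2.1 hold, let the states on $S_B$ be those of the ideal sampler, and let $k\ge k_B$. Then Algorithm 2 takes time $\ell k^{\mathcal O(1)}$, almost surely every decision it makes agrees with (2.2), and it fails with probability at most $2^{-k/2}$.*

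The probability includes the randomness of the states on $S_B$. A separator of length $\ell$ therefore costs $\ell(1+\log\ell)^{\mathcal O(1)}$ on average. We show in Section 5.4 that these costs sum to $\mathcal O(N)$.

## 3 Proofs for the conditional probabilities

### 3.1 The Pfaffian representation

Consider a finite graph with vertex set $V$ and edge weights $w_e\ge0$. For a set $P$ of edges, let $\partial P$ be its set of odd vertices and let $w(P)=\prod_{e\in P}w_e$. Expanding the product on the right shows that

$$
W(X):=\sum_{\partial P=X}w(P)=2^{-|V|}\sum_{\tau\in\{-1,1\}^V}\tau_X\prod_{e=\{v,v'\}}(1+w_e\tau_v\tau_{v'}), \tag{3.1}
$$

where $\tau_X=\prod_{v\in X}\tau_v$. In particular,

$$
W(X)\le W(\emptyset)\qquad\text{if all weights lie in }[0,1]. \tag{3.2}
$$

Now let $V=V_R=[-R,R]^2\cap\mathbb Z^2$. Let $A_R(w)$ be the sum of the blocks $A_0$ for $v\in V_R$ and the blocks $w_eJ$ for the edges inside $V_R$. We use the classical identity [15, 19]

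$$
|\operatorname{Pf}A_R(w)|=W(\emptyset). \tag{3.3}
$$

See [6] for a modern account. Since $W(\emptyset)\ge1$, the matrix $A_R(w)$ is invertible. The next lemma is also standard.

**Lemma 3.1.** *Let $K'=A_R(w)^{-1}$.*

*(i) For distinct terminals $a,a'$ at vertices $v,v'$ it holds that $|K'_{aa'}|\le W(\emptyset)^{-1}\sum_Pw(P)$. The sum is over all $P$ with $\partial P=\{v\}\triangle\{v'\}$ which contain neither the edge of $a$ nor that of $a'$.*

*(ii) For an edge $e$, write $W(\emptyset)=W_0+w_eW_1$ with $W_0,W_1$ independent of $w_e$. Then the diagonal block of $K'$ at $e$ is $-(W_1/W(\emptyset))J$.*

*Proof.* Up to sign, $K'_{aa'}\operatorname{Pf}A_R(w)$ is the Pfaffian of $A_R(w)$ with $a$ and $a'$ deleted. Group its terms by the set $P$ of lattice edges which they use. Each group contributes $\pm w(P)$ times a product of principal Pfaffians of $A_0$, one for each vertex. These are $\pm1$ for even order and zero for odd order, which gives (i).

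For (ii), the block is antisymmetric and hence equals $\lambda J$ for some $\lambda$. Differentiating the logarithm of (3.3) with respect to $w_e$ gives $W_1/W(\emptyset)=\frac12\operatorname{tr}(\lambda J^2)=-\lambda$. ∎

We turn to the whole plane. The symbol $A(\theta)$ of $A$ is obtained from $A_0$ by replacing the entries $(\mathsf R,\mathsf L)$, $(\mathsf L,\mathsf R)$, $(\mathsf U,\mathsf D)$, $(\mathsf D,\mathsf U)$ with $a_1,-\overline{a_1},a_2,-\overline{a_2}$, where $a_r=1+ze^{\mathrm i\theta_r}$. Its determinant is

$$
4+|a_1a_2|^2-4\operatorname{Re}a_1\operatorname{Re}a_2
=z(1-z^2)\big(m^2+4-2\cos\theta_1-2\cos\theta_2\big), \tag{3.4}
$$

with

$$
m=\frac{|z^2+2z-1|}{\sqrt{z(1-z^2)}},\qquad |z-z_c|\le m\lesssim1.
$$

For $z\ne z_c$ the inverse symbol is analytic, so that $K=A^{-1}$ exists and decays exponentially.

**Lemma 3.2.** *Let $z\ne z_c$, and let $K_R$ be the inverse of $A_R(w)$ for $w\equiv z$. Then $K_R\to K$ entrywise as $R\to\infty$, and all entries of $K$ have modulus at most one.*

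*Proof.* By Lemma 3.1(i) and (3.2), the entries of $K_R$ are bounded by one. Any entrywise subsequential limit $K_\infty$ is bounded and satisfies $AK_\infty=I$. The rows of $K$ are summable, so $K=K(AK_\infty)=(KA)K_\infty=K_\infty$. ∎

### 3.2 Proof of Theorem 2.2

We first impose the conditioning approximately and in a finite volume. Let $V_R$ contain the ring and let $y>1$. Choose the weights

$$
w_e=1\text{ on the ring},\qquad w_e=y\text{ on }\eta,\qquad w_e=0\text{ on }S\setminus\eta,\qquad w_e=z\text{ elsewhere}.
$$

Set $\Delta_e=w_e-z$ and $T=\operatorname{diag}(\Delta_{e_1}J,\dots,\Delta_{e_j}J)$. Then $A_R(w)$ differs from the matrix with constant weight $z$ by the invertible block $T$. Let

$$
M=(K_R)_{[j],[j]}+T^{-1},\qquad K'=A_R(w)^{-1}.
$$

Since $J^{-1}=-J$, Lemma 3.2 shows that $M\to M_j$ if we let first $y\to\infty$ and then $R\to\infty$. By the Woodbury formula, $M$ is invertible and

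$$
K'=K_R-(K_R)_{\cdot,[j]}M^{-1}(K_R)_{[j],\cdot},\qquad M^{-1}=T-TK'_{[j],[j]}T. \tag{3.5}
$$

*The exterior.* Let $W_{\rm out}(X)$ be the sum (3.1) for the graph on $V_R\setminus B$. By (3.2), we have $W_{\rm out}(X)\le W_{\rm out}(\emptyset)$. Equality holds if $X$ is a set of ring vertices of even size. Indeed, such a set is $\partial Q$ for some set $Q$ of ring edges, and $P\mapsto P\triangle Q$ preserves the weights.

A set $P\subset E(B)$ with $\partial_BP=\emptyset$ contains an even number of edges of $\delta B$, and these end on the ring. Writing $Z(X)=Z_B(S,\eta;X)$, we obtain

$$
y^{-|\eta|}W(\emptyset)\longrightarrow W_{\rm out}(\emptyset)Z(\emptyset)>0\qquad(y\to\infty). \tag{3.6}
$$

For the same reason, the distribution of $P\cap E(B)$ under the weights $w$ converges to $\nu_{B,S,\eta}$. By Lemma 3.1(ii), the diagonal block of $K'$ at $e_{j+1}$ therefore converges to $-(p_{j+1}/z)J$.

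*Entries with $e\ne e'$.* By (3.5) and Lemma 3.1(i), there are endpoints $v\in e$ and $v'\in e'$ with

$$
|(M^{-1})_{aa'}|\le\frac{|\Delta_e\Delta_{e'}|}{W(\emptyset)}\sum_{\substack{\partial P=\{v\}\triangle\{v'\}\\ e,e'\notin P}}w(P).
$$

We have $|\Delta_e|\le y$ on $\eta$ and $|\Delta_e|\le1$ otherwise. Hence only sets with $P\cap S=\eta\setminus\{e,e'\}$ contribute to the numerator at order $y^{|\eta|}$. The sum over their exterior parts is at most $W_{\rm out}(\emptyset)$. Adding $\eta\cap\{e,e'\}$ to $P\cap E(B)$ gives a term of $Z(X)$, for one fixed set $X\subset(e\cup e')\cap B$. By (3.6), the upper limit of the entry is at most $Z(X)/Z(\emptyset)$.

*Entries with $e=e'$.* By (3.5) and Lemma 3.1(ii), the diagonal block of $M^{-1}$ at $e$ is

$$
\Delta_e\Big(1-\frac{\Delta_eW_1}{W(\emptyset)}\Big)J=\Delta_e\frac{W_0+zW_1}{W(\emptyset)}J.
$$

For a ring edge, the scalar factor has modulus at most one. For $e\in S$, the leading terms in $y$ agree with $\eta$ on $S\setminus\{e\}$ and have either state at $e$. The upper limit of the modulus is thus at most $(Z(\emptyset)+Z(e\cap B))/Z(\emptyset)$.

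These bounds do not depend on $R$. A limit of matrices with bounded inverses is invertible, and the inverses converge. This proves that $M_j$ is invertible and satisfies (2.5). Passing to the limit in the first identity of (3.5) gives (2.4). ∎

### 3.3 Proof of Theorem 2.3

Replacing $z'$ with $z$ changes each sum (2.1) by a bounded factor, because $|E(B)|\lesssim\ell^2$. The matrix $M_j$ has $\mathcal O(\ell^2)$ entries. By (2.5), it suffices to bound the expectation of

$$
\rho_X=\frac{Z_B(S,\eta;X)}{Z_B(S,\eta;\emptyset)},\qquad X\subset B,\quad|X|\le4,
$$

by a polynomial in $\ell$, where all sums now have parameter $z$.

The set $S$ contains every edge between $B$ and $\Lambda\setminus B$, as well as $S_0\cap E(B)$. Summing first over the edges outside $E(B)\setminus S$ gives

$$
Z_\Lambda(S_0,\eta_0;X)=\sum_{\eta\subset S}\kappa(\eta)\,Z_B(S,\eta;X)
$$

with coefficients $\kappa(\eta)\ge0$ that do not depend on $X\subset B$. The probability of $\eta$ is $\kappa(\eta)Z_B(S,\eta;\emptyset)/Z_\Lambda(S_0,\eta_0;\emptyset)$. Thus the denominator of $\rho_X$ cancels in the expectation, and

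$$
\mathbb E\rho_X\le\frac{Z_\Lambda(S_0,\eta_0;X)}{Z_\Lambda(S_0,\eta_0;\emptyset)}. \tag{3.7}
$$

*Case (a).* Here $\eta_0=\emptyset$. Formula (3.1) applies to the edges in $E(\Lambda)\setminus S_0$ if we set $\tau=1$ outside $\Lambda$. As in (3.2), we obtain $\mathbb E\rho_X\le1$.

*Case (b).* Condition on the set $\eta'$ of walls in $\delta B$, and apply (3.7) with $(B,\delta B,\eta')$ in place of $(\Lambda,S_0,\eta_0)$. Put $X'=\partial_B\eta'$. By (3.1),

$$
\mathbb E[\rho_X\mid\eta']\le\frac{\langle\tau_{X\triangle X'}\rangle}{\langle\tau_{X'}\rangle},
$$

where $\langle\cdot\rangle$ is the Ising expectation on the vertices of $B$ with free boundary condition and inverse temperature $\operatorname{artanh}z$. This inverse temperature is at least $\beta_c$, since $z\ge z_c=\tanh\beta_c$.

The numerator vanishes if $|X|$ is odd. For even $|X|$ we use Griffiths' inequality $\langle\tau_{X_1}\rangle\langle\tau_{X_2}\rangle\le\langle\tau_{X_1\triangle X_2}\rangle$ [16]. It bounds the quotient by $1/\langle\tau_X\rangle$, and it bounds $\langle\tau_X\rangle$ from below by a product of at most two two-point functions. It also shows that these increase with the inverse temperature. The following standard estimate therefore completes the proof. ∎

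**Lemma 3.3.** *At $\beta_c$ there is a constant $c$ with $\langle\tau_v\tau_{v'}\rangle\ge(2\ell)^{-c}$ for all $v,v'\in B$.*

*Proof.* The left-hand side is the probability that $v$ and $v'$ are connected in the critical FK-Ising model on $B$ with free boundary condition [13]. By the main theorem of [9], a rectangle of bounded aspect ratio is crossed in either prescribed direction with probability bounded from below, uniformly in its size and its boundary condition.

Let $I_r\times I_r'$ be the intersection of $B$ with $v+[-2^r,2^r]^2$. Require that all edges in $I_0\times I_0'$ are open. For $0\le r\le\lceil\log_2\ell\rceil$, require a vertical crossing of $I_r\times I_r'$ and a horizontal crossing of $I_{r+1}\times I_r'$. These rectangles have bounded aspect ratio, and consecutive crossings intersect. Hence $v$ is connected to a vertical crossing of $B$.

Require the same for $v'$, and add a horizontal crossing of $B$. These $\mathcal O(1+\log\ell)$ increasing events together connect $v$ to $v'$, and the FKG inequality gives the claim. ∎

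## 4 Proofs of the approximation properties

In this section the parameter is $z_k$, so that $\varepsilon^2\le m\lesssim1$.

### 4.1 Asymptotic smoothness of the kernel

The $4\times4$ block of $K$ between vertices $v$ and $v'$ depends only on $x=v-v'$, and we denote it by $K(x)$. The adjugate of $A(\theta)$ is a trigonometric polynomial of degree at most one in each variable. By (3.4),

$$
K(x)=\sum_{r\in\{-1,0,1\}^2}c_r\,\Gamma(x+r), \tag{4.1}
$$

where the matrices $c_r$ are bounded and rational in $z_k$, and

$$
\Gamma(x)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{e^{\mathrm i\theta\cdot x}\,\mathrm d\theta}{m^2+4-2\cos\theta_1-2\cos\theta_2}.
$$

Integrating over $\theta_2$ gives, for $x\in\mathbb Z^2$ with $x_2\ge0$,

$$
\Gamma(x)=\frac1{2\pi}\int_0^\pi\frac{\cos(\theta x_1)\,e^{-\gamma(\theta)x_2}}{\sinh\gamma(\theta)}\,\mathrm d\theta,
\qquad
\gamma(\theta)=2\operatorname{arsinh}\sqrt{\tfrac{m^2}4+\sin^2\tfrac\theta2}. \tag{4.2}
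$$

We use (4.2) to extend $\Gamma$ to real $x$ with $x_2>0$. The lattice function $\Gamma$ is invariant under reflections and under exchanging the coordinates, so there are corresponding extensions to the other three half-planes.

**Lemma 4.1.** *For $x_2>0$ and $q_1,q_2\in\mathbb N_0$ with $q=q_1+q_2$, it holds that*

$$
|\partial_1^{q_1}\partial_2^{q_2}\Gamma(x)|\le m^{-1}\,2^q\,q!\,x_2^{-q}.
$$

*Proof.* We have $\sinh\gamma\ge2\sinh(\gamma/2)\ge m$. The function $2\operatorname{arsinh}\sin(\theta/2)$ is concave on $[0,\pi]$, vanishes at zero, and exceeds $\pi/2$ at $\pi$. Hence $\gamma(\theta)\ge\theta/2$. Differentiate under the integral and use $\theta^{q_1}\gamma^{q_2}e^{-\gamma x_2}\le2^q\gamma^qe^{-\gamma x_2}\le2^qq!\,x_2^{-q}$. ∎

Thus each extension is asymptotically smooth in cones around its axis. In the terminology of [8], the Gevrey index is one.

### 4.2 Interpolation on admissible blocks

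Enclose the ring in a lattice square whose side is a power of two and at most $4\ell$. We call a pair $Q\times Q'$ of its dyadic subsquares of side $h$ *admissible* if $\operatorname{dist}_\infty(Q,Q')\ge8h$. Starting from the whole square paired with itself, we subdivide every pair until it is admissible or $h=1$. The resulting *blocks* partition the pairs of vertices. The parent of a block is not admissible, so a block of side $h$ satisfies $\operatorname{diam}(Q\cup Q')\lesssim h$. In particular, each square occurs in $\mathcal O(1)$ blocks.

Consider a block with $h\ge2$. One coordinate of $v-v'$ has constant sign and modulus at least $8h$ for $v\in Q$ and $v'$ in the convex hull of $Q'$. We extend $K$ by (4.1) and the corresponding version of (4.2). We then interpolate in $v'$ with $q=4k$ Chebyshev nodes per direction,

$$
K(v-v')\approx\sum_\xi K(v-\xi)L_\xi(v'), \tag{4.3}
$$

where the $L_\xi$ are the Lagrange polynomials.

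On an interval of length $h$, the interpolation error for a function $f$ is at most $2(h/4)^q\|f^{(q)}\|_\infty/q!$, and the Lebesgue constant is at most $q$. Lemma 4.1 applies with $x_2\ge7h$. The entrywise error in (4.3) is therefore

$$
\lesssim q\,m^{-1}14^{-q}\lesssim k\,\varepsilon^{13}. \tag{4.4}
$$

For $h=1$ we use the single node $\xi=v'$, and (4.3) is exact.

### 4.3 Proof of Theorem 2.4

An index is a tuple $(Q,Q',\xi,\mathsf T')$ consisting of a block, one of its nodes, and a terminal type. For a terminal $a$ of type $\mathsf T$ at a vertex $v$, define the row vectors

$$
\begin{aligned}
f_a(Q,Q',\xi,\mathsf T')&=\mathrm i\,\mathbf 1_{v\in Q}\,K(v-\xi)_{\mathsf T\mathsf T'},\\
g_a(Q,Q',\xi,\mathsf T')&=\mathbf 1_{v\in Q'}\,\mathbf 1_{\mathsf T=\mathsf T'}\,L_\xi(v).
\end{aligned}
$$

Then $f_ag_{a'}^*$ approximates $\mathrm iK_{aa'}$ with the error (4.4).

Call a block *active at $j$* if $Q'$ contains an endpoint of some $e_l$ with $l\le j$, and $Q$ contains an endpoint of some $e_{l'}$ with $l'>j$. Let $\mathcal A_j$ be the set of indices of the active blocks. The first condition is increasing in $j$ and the second is decreasing, so each block is active on an interval.

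Let $F_j$ and $G_j$ consist of the rows $f_a$ and $g_a$ for the two terminals of $e_j$, restricted to $\mathcal A_{j-1}$ and $\mathcal A_j$, respectively. For $l<j$, a block contributing to the product of these rows is active at both $l$ and $j-1$. Hence the restriction does not change $F_jG_l^*$.

We now count the blocks of side $h$ which are active at $j$. The edges $e_l$ and $e_{l'}$ in the definition are at distance $\mathcal O(h)$. Recalling the five groups from Section 2.2.3, there are three cases.

- The edges belong to the same group. Then $e_j$ is listed between them, so $Q'$ is within $\mathcal O(h)$ of $e_j$.
- Their groups follow perpendicular lines. Then $Q'$ is within $\mathcal O(h)$ of one of the six intersection points of such lines.
- Their groups follow distinct parallel lines. These are at least $\ell/3$ apart, so $h\gtrsim\ell$, and $Q'$ is again within $\mathcal O(h)$ of $e_j$.

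Thus $\mathcal O(1)$ blocks of each side are active. There are $\mathcal O(k)$ possible sides and $\mathcal O(k^2)$ indices per block, which gives $|\mathcal A_j|\lesssim k^3$. Each terminal occurs in $\mathcal O(k)$ blocks, so all these sets can be listed in time $\ell k^{\mathcal O(1)}$.

The entries of $F_j$ are $\mathcal O(\varepsilon^{-2})$ and those of $G_j$ are $\mathcal O(k^2)$, which gives the norm bounds. By Lemma A.1, each of these entries, and each entry of $D_j=\mathrm iK_{jj}$, can be computed with error $\mathcal O(\varepsilon^{20})$ in time $k^{\mathcal O(1)}$. We round them to $\varepsilon^{20}(\mathbb Z+\mathrm i\mathbb Z)$, keeping $D_j$ Hermitian. Together with (4.4), the total error in the spectral norm is $\lesssim\ell(k\varepsilon^{13}+k^3\varepsilon^{17})$, and hence at most $\varepsilon^7$. ∎

## 5 Derivation of Algorithm 2 and complexity analysis

### 5.1 Elimination in the compressed format

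We show that the rounded recursion is an exact elimination for a nearby matrix. Fix one of the two signs and drop it from $Y_j$, $V_j$, $\Pi_j$, and $\Theta_j$. An index discarded in step 2(d) never occurs in a later $F_l$ or $G_l$. For the analysis we may therefore keep its row and column without rounding. Then

$$
Y_r=Y_{r-1}+V_r\Theta_r^{-1}V_r^*+\mathcal E_r
$$

with Hermitian rounding errors satisfying $\|\mathcal E_r\|\le\varepsilon^{19}$. Write $H_j=\mathrm iM_j(z_k)$. If the algorithm reaches step $j$, we define

$$
H'=\widetilde H_{[j],[j]}+\operatorname{diag}(\mathrm i\,d_lJ)_{l\le j}\pm tI,
\qquad
\widehat H_j^\pm=H'-\Big[\sum_{r<\min(l,l')}F_l\mathcal E_rF_{l'}^*\Big]_{l,l'\le j}.
$$

**Lemma 5.1.** *The pivots of block Gaussian elimination applied to $\widehat H_j^\pm$ are $\Theta_1,\dots,\Theta_j$. If $d_j$ is replaced with zero, the last pivot is $\Pi_j$. For either value of $d_j$,*

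$$
\|\widehat H_j^\pm-(H_j\pm tI)\|\le\varepsilon^6. \tag{5.1}
$$

*If $\|(\widehat H_j^\pm)^{-1}\|\le2\varepsilon^{-5}$, then $\Theta_j$ is invertible and $\|Y_j\|\le\varepsilon^{-12}$.*

*Proof.* We claim that after $r$ elimination steps the block in position $(l,l')$, with $l,l'>r$, equals

$$
H'_{ll'}-F_lY_rF_{l'}^*-\sum_{r<r'<\min(l,l')}F_l\mathcal E_{r'}F_{l'}^*. \tag{5.2}
$$

This holds for $r=0$. If it holds for $r-1$, then the next pivot is $\Theta_r$, and the blocks below it are $F_l(G_r^*-Y_{r-1}F_r^*)=F_lV_r$. Elimination subtracts $F_lV_r\Theta_r^{-1}V_r^*F_{l'}^*$. Absorbing the term $r'=r$ into $Y_r$ gives (5.2), and with it the statements on the pivots.

The rounding terms in $\widehat H_j^\pm$ have total norm at most $s^2\varepsilon^{-6}\varepsilon^{19}\le\varepsilon^{12}$. Together with Theorem 2.4, this gives (5.1).

For the last statement, an invertible $\widehat H^\pm_j$ has an invertible last pivot. Append a block row and column for which the matrix $F$ is the identity and the diagonal block of $H'$ is zero. Then (5.2) with $r=j$ yields

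$$
Y_j=\sum_{r\le j}\mathcal E_r+\widehat G^*(\widehat H_j^\pm)^{-1}\widehat G,
$$

where $\widehat G$ has the block rows $G_l-\sum_{r<l}F_l\mathcal E_r$, $l\le j$. Each of these has norm at most $2\varepsilon^{-3}$, so $\|Y_j\|\le1+8s\varepsilon^{-11}\le\varepsilon^{-12}$. ∎

### 5.2 Enclosures for Schur complements

For a Hermitian $2\times2$ block matrix $H$ with invertible leading block $H_{11}$, let $\Pi(H)=H_{22}-H_{21}H_{11}^{-1}H_{12}$. Along a smooth path of such matrices,

$$
\frac{\mathrm d}{\mathrm d\lambda}\Pi(H)=\Phi^*\,\frac{\mathrm dH}{\mathrm d\lambda}\,\Phi,
\qquad
\Phi=\begin{pmatrix}-H_{11}^{-1}H_{12}\\ I\end{pmatrix}. \tag{5.3}
$$

**Lemma 5.2.** *Let $H^-\preceq H\preceq H^+$ in the semidefinite order. Suppose that $H_{11}^-$ and $H_{11}^+$ are invertible and have equally many negative eigenvalues. Then $H_{11}$ is invertible and $\Pi(H^-)\preceq\Pi(H)\preceq\Pi(H^+)$.*

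*Proof.* By the min-max principle, each eigenvalue of a matrix between $H_{11}^-$ and $H_{11}^+$ lies between two nonzero numbers of the same sign. The leading block is thus invertible on the segments from $H^-$ to $H$ and from $H$ to $H^+$. On both segments, (5.3) is positive semidefinite. ∎

### 5.3 Proof of Theorem 2.5

*Time.* Step 1 takes time $\ell k^{\mathcal O(1)}$ by Theorem 2.4. The test in step 2(d) ensures that each iteration starts from numbers with $\mathcal O(k)$ bits. An iteration consists of a bounded number of products of matrices of size $\mathcal O(k^3)$ and one $2\times2$ inversion for each sign. It therefore takes time $k^{\mathcal O(1)}$, and there are $\mathcal O(\ell)$ iterations.

*Correctness.* Let $j>b$, and assume that all earlier decisions agree with (2.2). They are then feasible almost surely. Take $d_j=0$ for the moment. By (2.4),

$$
\Pi(H_j)=\frac{p_j(z_k)}{z_k}(-\mathrm iJ),
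$$

and $-\mathrm iJu=u$. Since $t\ge\varepsilon^4$, estimate (5.1) gives $\widehat H_j^-\preceq H_j\preceq\widehat H_j^+$. By Lemma 5.1 and Sylvester's law of inertia, the first test in step 2(b) verifies the hypothesis of Lemma 5.2. If it is passed, then

$$
z_k\,u^*\Pi_j^-u\le p_j(z_k)\le z_k\,u^*\Pi_j^+u.
$$

By (2.8), the interval $I_j$ contains $p_j(z)$. A decision made in step 2(b) thus agrees with (2.2).

*Failure probability.* We consider three events, defined in terms of $t$ and the states of the ideal sampler.

1. For all $b\le j\le s$, it holds that $\|H_j^{-1}\|\le\varepsilon^{-1}$.
2. For all $j<b$, both $t$ and $-t$ have distance at least $\varepsilon^5$ from the spectrum of $H_j$.
3. For all $j>b$, it holds that $|U_j-p_j|>4\varepsilon$.

By Theorem 2.3 and Markov's inequality, the first event fails with probability $\lesssim\ell^{c_0+1}\varepsilon$. The second involves $\mathcal O(\ell^2)$ eigenvalues which are independent of $t$. Each excludes at most four of the $\varepsilon^{-1}$ values of $t$, so this event fails with probability $\lesssim\ell^2\varepsilon$. Since $U_j$ is independent of $p_j$, the third fails with probability $\lesssim\ell\varepsilon$. By the choice of $\alpha$, the sum of these probabilities is at most $\varepsilon^{1/2}$.

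It remains to show that the algorithm succeeds if all three events occur. Suppose that it has reached step $j$.

If $j>b$, we first check step 2(b), again with $d_j=0$. By (5.1), the matrices $\widehat H_j^\pm$ are within $3\varepsilon^4$ of $H_j$. By the first event, every matrix on the segment between them has a leading block with the inertia of $H_{j-1}$ and with inverse of norm at most $2\varepsilon^{-1}$. The inertia test is thus passed. The entries of $K$ are bounded by one, so $\|\Phi\|^2\lesssim\ell\varepsilon^{-2}$ on this segment. Then (5.3) gives

$$
\|\Pi_j^+-\Pi_j^-\|\lesssim\ell\varepsilon^{2}.
$$

Hence $I_j$ has length at most $3\varepsilon$. Since it contains $p_j$, the third event implies that a decision is made.

For steps 2(c) and 2(d), estimate (5.1) yields $\|(\widehat H_j^\pm)^{-1}\|\le2\varepsilon^{-5}$. This follows from the second event if $j<b$ and from the first if $j\ge b$. By Lemma 5.1, neither step fails. ∎

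### 5.4 Proof of Theorem 2.1

We proceed from the root to the leaves. By Theorem 2.5, almost surely some call of Algorithm 2 succeeds on each non-leaf cluster, and it returns the states given by (2.2). These states are a function of the $U_j$ and the earlier states alone, so repeating the call introduces no bias.

On a leaf, the required probabilities are rational functions of $z$ of bounded degree, with denominators bounded from below. Comparing them digit by digit with uniform random variables takes constant expected time. Hence Algorithm 1 terminates almost surely and has the Ising distribution as its output distribution.

Let $p$ be the exponent of $k$ in the time bound of Theorem 2.5. An order $k>k_B$ is used only if the order $k-1$ has failed. The expected time spent on $B$ is therefore

$$
\lesssim\ell_B\Big(k_B^p+\sum_{k>k_B}k^p\,2^{-(k-1)/2}\Big)\lesssim\ell_B(1+\log_2\ell_B)^p.
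$$

Finally, consider the clusters with $2^r\le\ell_B<2^{r+1}$, where $r\ge1$. Each has at least $4^r/3$ vertices. Two successive cuts reduce the longer side from $\ell$ to at most $\lceil\ell/2\rceil$, so each vertex lies in at most four of them. Their number is thus at most $12N4^{-r}$. The total expected time is

$$
\lesssim N+\sum_{r\ge1}N\,4^{-r}\,2^{r}(r+2)^p\lesssim N.\qquad∎
$$

## 6 Conclusion

We have shown that critical slowing down is not intrinsic to sampling the Ising model on the square. The fermionic covariance kernel is data sparse along separators, and conditioning on typical wall configurations amplifies errors only polynomially. An order which is logarithmic in the size of the cluster thus suffices with high probability. The variable-order principle turns this into a linear total cost, and the rarely used higher orders remove all bias.

The result is asymptotic. We have neither optimized the constants nor implemented the algorithm. The proof uses the Pfaffian structure and a translation invariant kernel, so it does not cover external fields or disordered couplings. It also does not cover periodic boundary conditions, or non-constant boundary conditions for $\beta>\beta_c$. In the latter case a forced interface can make the quotient in (3.7) exponentially large.

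## A Evaluation of the kernel

After a lattice symmetry, all arguments of $\Gamma$ in Section 4 satisfy $0\le x_2\lesssim\ell$ and $|x_1|\lesssim1+x_2$. On admissible blocks this holds because $x_2\ge7h$ and $|x|\lesssim h$. On the remaining blocks, $x$ is a bounded integer vector.

**Lemma A.1.** *For such $x$ and $\varepsilon^2\le m\lesssim1$, the integral (4.2) can be computed with error $\varepsilon^{25}$ in time $k^{\mathcal O(1)}$.*

*Proof.* The integrand is bounded by $m^{-1}$, so the interval $[0,\varepsilon^{30}]$ may be dropped. Let $\theta_0\in[\varepsilon^{30},\pi]$, and let $\theta$ be complex with $|\theta-\theta_0|\le c\theta_0$ for a small constant $c$. Since $\sin(\theta_0/2)\ge\theta_0/\pi$, we have $\sin^2(\theta/2)=(1+\mathcal O(c))\sin^2(\theta_0/2)$. It follows that $\gamma$ is analytic on this disc, with $\gamma(\theta)=(1+\mathcal O(c))\gamma(\theta_0)$. For small $c$ we obtain

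$$
|\sinh\gamma(\theta)|\ge\operatorname{Re}\gamma(\theta)\ge\theta_0/4,
\qquad
|\cos(\theta x_1)|\le e^{c\theta_0|x_1|}\lesssim e^{\theta_0x_2/4}.
$$

The integrand is therefore analytic and $\mathcal O(1/\theta_0)$ on the disc. On $[\theta_0,(1+c/2)\theta_0]$, its Taylor polynomial of degree $30k$ has error $\mathcal O(\varepsilon^{30}/\theta_0)$. A Gauss rule with $\mathcal O(k)$ nodes thus has error $\mathcal O(\varepsilon^{30})$ on this interval, or on any subinterval. A total of $\mathcal O(k)$ such intervals covers $[\varepsilon^{30},\pi]$.

The nodes, the weights, and the elementary functions involved can be computed to $\mathcal O(k)$ bits in time $k^{\mathcal O(1)}$. The same holds for the Chebyshev nodes and the Lagrange polynomials in (4.3). ∎
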